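\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\allowdisplaybreaks[1]

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Mgnbar}{\overline{\mathcal{M}}_{g,n}}
\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\ecc}{ecc}
\DeclareMathOperator{\med}{med}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Brownian surfaces of large genus]{Psi-class intersection numbers and the diameter of Brownian surfaces of large genus}
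\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Using the large genus asymptotics of psi-class intersection numbers, we determine the size of the Brownian surface of genus $g$ and area one as $g\to\infty$. Its typical distance, radius and diameter are asymptotic to one, two and three times $(80g)^{-1/4}\log g$. We also find the limit laws of the distance profile and of the eccentricity of a random point.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statements of the results}\label{s1}

Let $\Mgnbar$ be the moduli space of stable curves of genus $g$ with $n$ marked points, and let $\psi_1,\dots,\psi_n$ be its cotangent classes. For $d_1+\dots+d_n=3g-3+n$ write
\[
\langle\tau_{d_1}\cdots\tau_{d_n}\rangle_g=\int_{\Mgnbar}\psi_1^{d_1}\cdots\psi_n^{d_n}.
\]
Witten's conjecture \cite{Wi}, proved by Kontsevich \cite{K}, came from the expectation that two models of two-dimensional gravity agree. One is built from these numbers, and the other from random gluings of polygons. Here is one precise form of the agreement. By Bender and Canfield \cite{BC}, the number of rooted bipartite quadrangulations of genus $g$ with $N$ faces is asymptotic to $t_gN^{5(g-1)/2}12^N$ as $N\to\infty$. The constants $t_g$ and the numbers $\langle\tau_2^{3g-3}\rangle_g$ are both governed by the Painlev\'e~I equation (see \cite{GJ,BGR,GLM} and \cite{IZ}, respectively), and
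\beq\label{tg}
t_g=\frac{\langle\tau_2^{3g-3}\rangle_g}{2^{3g-4}\,(3g-3)!\;\Gamma\bigl(\frac{5g-5}2\bigr)},\qquad g\ge2 .
\eeq

The large genus behavior of the intersection numbers was conjectured by Delecroix, Goujard, Zograf and Zorich \cite{DGZZ1}. Aggarwal \cite{Agg} proved the conjecture for $n=o(\sqrt g)$. Guo and Yang \cite{GY} found another proof for $n=O(\log g)$ and predicted the polynomiality of the higher corrections, which was established in \cite{EGGGL}. The following recent theorem has no restriction on~$n$.

\smallskip
\noindent{\bf Theorem A} (Guo--Yang--Zagier \cite[Theorem 1]{GYZ}). {\it Uniformly in $n\ge1$ and in $d_1,\dots,d_n\ge1$ with $d_1+\dots+d_n=3g-3+n$,}
\[
\frac{2^{2g}\prod_{j=1}^n(2d_j+1)!!}{3^{2g-2+n}\,(2g-3+n)!}\,\langle\tau_{d_1}\cdots\tau_{d_n}\rangle_g=\frac1\pi+O\Bigl(\frac1g\Bigr).
\]

\smallskip
A main purpose of such estimates is to understand the geometry of random surfaces of large genus. This has been carried out for hyperbolic surfaces, starting with \cite{Mir}, and for square-tiled surfaces in \cite{DGZZ2}. Here we treat the random metric of two-dimensional gravity itself.

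Take a uniform rooted bipartite quadrangulation of genus $g$ with $N$ faces. Multiply its graph distance by $(9/(8N))^{1/4}$, and put the uniform probability measure on its vertices. As $N\to\infty$ this space converges in distribution to a compact metric measure space $(S_g,d,\vol)$, the {\it Brownian surface} of genus $g$. This is due to Le Gall \cite{LG} and Miermont \cite{Mi} for $g=0$, and to Bettinelli and Miermont \cite{BM} in general. Put
\[
d_g:=(80g)^{1/4}\,d,\qquad \ecc(x):=\max_{y\in S_g}d_g(x,y).
\]
The radius $\rad S_g$ and the diameter $\diam S_g$ are the minimum and the maximum of the function $\ecc$. Our main result is the following.

\begin{thm}\label{thm1}
There is an absolute constant $C$ such that, with probability tending to $1$ as $g\to\infty$,
\[
|\diam S_g-3\log g|\le C\log\log g,\qquad |\rad S_g-2\log g|\le C\log\log g .
\]
\end{thm}
\noindent We prove it in Section~\ref{s3}. For quadrangulations it says that if first $N\to\infty$ and then $g\to\infty$, the diameter is asymptotic in probability to $3\,(N/(90g))^{1/4}\log g$.

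The view from a random point can be described more precisely. Let $\med(x)$ be the least median of the function $d_g(x,\cdot)$ with respect to $\vol$. Recall that a standard Gumbel variable has distribution function $\exp(-e^{-s})$.

\begin{thm}\label{thm2}
Let $x$ be a point of $S_g$ chosen according to $\vol$, and let $g\to\infty$.
\begin{enumerate}
\item[(i)] The image of $\vol$ under $y\mapsto d_g(x,y)-\med(x)$ converges weakly, in probability, to the logistic law $\dfrac{dr}{4\cosh^2(r/2)}$.
\item[(ii)] The pair
\[
\bigl(\med(x)-\log(120g),\ \ecc(x)-\med(x)-\log(120g)\bigr)
\]
converges in distribution to a pair of independent standard Gumbel variables.
\end{enumerate}
In particular, if $y$ is a second point chosen independently according to $\vol$, then
\beq\label{twopoint}
\lim_{g\to\infty}\PP\bigl(d_g(x,y)>\log(120g)+s\bigr)=\int_0^\infty\frac{e^{-u}\,du}{1+ue^{s}},\qquad s\in\mathbb R .
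\eeq
\end{thm}
\noindent We prove it in Section~\ref{s4}.

\begin{remark}
In fixed genus, the convergence of the distance profile of quadrangulations is due to Chapuy \cite{Ch}, and Guitter \cite{Gu} computed the two-point function for $g=1$. The closest work on large genus that we know concerns triangulations with $N$ faces whose genus is proportional to $N$. Budzinski and Louf \cite{BL} found their local limit. Budzinski, Chapuy and Louf \cite{BCL} proved that their typical distance and diameter have order $\log N$. They conjectured that both are asymptotic to constant multiples of $\log N$, with ratio~$3$. Theorems \ref{thm1} and \ref{thm2} prove the counterpart of this conjecture for Brownian surfaces, with explicit constants. We do not treat the regime in which $g$ is proportional to $N$.
\end{remark}

Let us describe the method. By the bijection of Chapuy, Marcus and Schaeffer \cite{CMS}, the distances to a random point are the labels on a one-face trivalent graph decorated with Brownian trees. The trees are well understood. The difficulty lies in the graph, which has $4g-2$ vertices and a nonuniform law. We order its vertices by label and record the number of edges that cross each level. This gives a lattice path, and an elementary inequality bounds its weight by a multiple of the law of a walk with independent steps.

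The total weight of all the graphs is an explicit multiple of $\langle\tau_2^{3g-3}\rangle_g$. Theorem~A shows that our bound exceeds this total by at most a power of $g$ (Proposition~\ref{prop1}). Hence every sufficiently rare event for the walk is also rare for the surface. It follows that most labels on the graph stay in a bounded window, and that the extreme distances are produced by the trees.

\begin{remark}
The lattice paths are those of the perturbation series of the cubic oscillator. The choice of the walk is guided by the instanton which governs high orders of such series, as in Bender--Wu \cite{BW} and Lipatov \cite{Li}; no result of these papers is used. From Theorem~A we need only the case $d_1=\dots=d_n=2$, which also follows from the analysis of Painlev\'e~I in \cite{Ka}.
\end{remark}

The factors $1,2,3$, and the limit laws of $d_g(x,y)$ and $\ecc(x)$, agree with those found by Janson \cite{Ja} for the complete graph with exponential edge lengths, with $120g$ in the role of the number of vertices. For that model the limit law of the diameter is known \cite{BH}. This suggests the following refinement of Theorem~\ref{thm1}, which we have not proved.

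\begin{conj}
Let $(X_i)$ be a Poisson process of intensity $e^{-s}ds$ on $\mathbb R$, and let $G_{ij}$ be standard Gumbel variables, independent of each other and of $(X_i)$. Then $\diam S_g-3\log(120g)$ converges in distribution to $\max_{i<j}(X_i+X_j-G_{ij})$.
\end{conj}

Section~\ref{s2} recalls the construction of $S_g$ and contains the comparison with independent steps. Sections \ref{s3} and \ref{s4} prove Theorems \ref{thm1} and \ref{thm2}. Three auxiliary lemmas are proved in Appendix~\ref{app}.

\section{Psi-class intersection numbers and the skeleton of $S_g$}\label{s2}

\noindent{\it Notations.}

1. Put $V=4g-2$ and $L=\log g$. The genus is always large. The letters $c,C$ denote positive absolute constants which may change from line to line. An event is {\it likely} if its probability tends to $1$, and {\it very likely} if its probability is $1-O(g^{-2})$. We write $Y=O_P(g)$ if $Y/g$ is tight.

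\smallskip
2. A {\it scheme} is a rooted trivalent map of genus $g$ with one face. It has $V$ vertices, $6g-3$ edges and no loops. An {\it ordered scheme} is a scheme with a total order on its vertices. For an ordered scheme let $b_j$ be the number of edges joining the first $j$ vertices to the others. Thus $b_0=b_V=0$, and $b_j\ge1$ for $0<j<V$. Set
\[
W_g:=\sum_{\text{ordered schemes}}\ \prod_{j=1}^{V-1}\frac1{b_j}.
\]

3. Let $p_\sigma$ be the centered Gaussian density of variance $\sigma$. Let $\NN$ be the excursion measure of the Brownian snake started at $0$ \cite{LGbook}. We view it as a measure on trees $\tau$ with real labels, and write $|\tau|$ for the mass (duration) of $\tau$. It is normalized by $\NN(1-e^{-\mu|\tau|})=\sqrt{\mu/2}$.

\smallskip
4. Define a $\sigma$-finite measure $\mathfrak M_g$ as follows. Choose a scheme, edge lengths $\sigma_e>0$, and vertex labels $y_v$ modulo a common translation, with weight
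\[
\prod_{e=vw}p_{\sigma_e}(y_v-y_w)\,d\sigma\,dy .
\]
Extend the labels along the edges by independent Brownian bridges. We call the result the {\it skeleton}. On each of the two sides of each edge, graft a Poisson collection of trees with intensity $2\,du\otimes\NN$, where $du$ is length. The labels of each tree are shifted by the label of its root. Let $\cA$ be the total mass of the trees. Going once around the face gives a continuous label function $\Lambda:[0,\cA]\to\mathbb R$.

\smallskip
We use the following description of the Brownian surface.

\smallskip
\noindent{\bf Theorem B} (\cite{CMS,Be,BM}). {\it Under $\mathfrak M_g$ conditioned on $\cA=1$, there is a random continuous pseudo-metric $D$ on $[0,1]$ whose quotient space, with the image of Lebesgue measure, is $(S_g,d,\vol)$. The functions $D$, $\Lambda$ and the height function of the trees are, along a subsequence, the joint uniform limit in distribution of their rescaled analogues for quadrangulations. If $s_*$ minimizes $\Lambda$, then
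\beq\label{D}
D(s_*,s)=\Lambda_s-\min\Lambda,\qquad D(s,t)\le\Lambda_s+\Lambda_t-2\min_{[s,t]}\Lambda\quad(s\le t).
\eeq
Given the surface, the image $x_*$ of $s_*$ has law $\vol$. Moreover,}
\beq\label{tW}
t_g=\frac{3^g\,W_g}{2^{11g-7}\,(6g-3)\,\Gamma\bigl(\frac{5g-3}2\bigr)} .
\eeq

\smallskip
It is convenient to randomize the area. Multiply masses by $a$, edge lengths by $a^{1/2}$, and labels and distances by $a^{1/4}$. This scaling shows that the image of $\mathfrak M_g$ under $\cA$ is proportional to $a^{(5g-5)/2}da$. {\it From now on $\PP$ is the probability measure proportional to $e^{-\cA/32}\,\mathfrak M_g$.} Under $\PP$ we obtain a surface $(S,D)$ of area $\cA$. It is $S_g$ rescaled by an independent Gamma variable $\cA$ of shape $(5g-3)/2$ and rate $1/32$. Hence $\cA\le81g$ is very likely, and
\beq\label{rescale}
D=\cA^{1/4}d=\bigl(1+O_P(g^{-1/2})\bigr)\,d_g .
\eeq
We shall see that the diameter is likely $O(L)$. So it suffices to prove both theorems with $D$ in place of $d_g$, and $\ecc$, $\med$, $\rad$, $\diam$ will refer to~$D$.

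The factor $e^{-\cA/32}$ gives each edge the weight $\exp(-4\sigma_e\NN(1-e^{-|\tau|/32}))=e^{-\sigma_e/2}$. We have
\beq\label{green}
\int_0^\infty e^{-k^2\sigma/2}p_\sigma(l)\,d\sigma=k^{-1}e^{-k|l|},\qquad k>0 .
\eeq
Order the vertices by their labels $y_1<\dots<y_V$, and normalize by $y_{V/2}=0$. Then $\sum_{e=vw}|y_v-y_w|=\sum_jb_j(y_{j+1}-y_j)$. Therefore $\PP$ is sampled in four steps.
\begin{enumerate}
\item[(P1)] Choose an ordered scheme with probability $W_g^{-1}\prod_{j=1}^{V-1}b_j^{-1}$.
\item[(P2)] Choose the gaps $y_{j+1}-y_j$ independently, exponential with rates $b_j$.
\item[(P3)] For an edge $e$ let $y_e^-<y_e^+$ be the labels of its ends, and $l_e=y_e^+-y_e^-$. Independently for each edge, choose $\sigma_e$ with density $e^{l_e-\sigma/2}p_\sigma(l_e)$, and then the Brownian bridge.
\item[(P4)] Graft a Poisson collection of trees with intensity $du\otimes\nn$, counting both sides together, where $\nn:=4e^{-|\tau|/32}\,\NN$.
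\end{enumerate}

We record some formulas for the last two steps. Let $\nu_e$ be the occupation measure of the labels along $e$, and $\nu=\sum_e\nu_e$. Let $O_e^+$ and $O_e^-$ be the amounts by which these labels overshoot $y_e^+$ upwards and $y_e^-$ downwards. Write $\EE'$ and $\PP'$ for conditioning on the outcome of (P1) and (P2). By \eqref{green},
\beq\label{edge1}
\EE' e^{3\sigma_e/8}=2e^{l_e/2},\qquad \EE' e^{-3\sigma_e/2}\le\tfrac12,\qquad \EE' e^{3l_e^2/(8\sigma_e)}=e^{l_e/2}.
\eeq
Brownian motion killed at rate $1/2$ has Green function $e^{-|x-y|}$. So the Markov property gives
\beq\label{edge2}
\EE'\nu_e(dr)=e^{-2\dist(r,[y_e^-,y_e^+])}\,dr,\qquad \PP'(O_e^\pm\ge h)=e^{-2h}\quad(h\ge0).
\eeq

For the trees we use three standard facts about the Brownian snake \cite{LGbook,De}. First, by the spinal decomposition and \eqref{green}, the mean under $\nn$ of the label occupation measure of a tree is
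\beq\label{tree1}
\Bigl(4\int_0^\infty e^{-\sigma/2}p_\sigma(r)\,d\sigma\Bigr)dr=4e^{-|r|}\,dr .
\eeq
Second, let $u(x)$ be the integral of $1-e^{-\mu|\tau|}\mathbf 1\{\text{all labels lie in }(a,b)\}$ under the snake measure started at $x\in(a,b)$. Then $u''=4u^2-2\mu$. Third, for the interval $(0,\infty)$ one has $u(x)=\sqrt{\mu/2}\,\bigl(3\coth^2((2\mu)^{1/4}x)-2\bigr)$. Write $\max\tau$ and $\min\tau$ for the extreme labels of $\tau$ relative to its root. With $\mu=1/32$ the third fact becomes
\beq\label{tree2}
\nn(\max\tau\ge h)=\nn(\min\tau\le-h)=v(h):=\frac{6e^{-h}}{(1-e^{-h})^2},\qquad h>0.
\eeq

The next two lemmas are proved in Appendix~\ref{app}.

\begin{lemma}\label{both}
For $h,h'\ge1$ we have $\nn(\max\tau\ge h,\ \min\tau\le-h')\le512\,e^{-h-h'}$.
\end{lemma}

\begin{lemma}\label{neck}
Almost surely the following holds. If a grafted tree $\tau$ occupies the time interval $[\alpha,\beta]$, then for $s\in[\alpha,\beta]$ and $t\notin[\alpha,\beta]$,
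\[
D(s,t)\ge D(\alpha,t)+(\Lambda_s-\Lambda_\alpha)-2\,|\min\tau| .
\]
\end{lemma}

We now come to the main step, which concerns (P1). Consider the probability density
\[
\rho(r):=\frac{15}{32\cosh^6(r/2)},\qquad \rho'(r)=-3\tanh(r/2)\,\rho(r),
\]
and its distribution function $F$. Define $r_1<\dots<r_V$ by $F(r_j)=(j-\frac12)/V$, and put $\Delta_j=r_{j+1}-r_j$. Since $F(r)$ is comparable to $e^{3r}$ for $r\le0$,
\beq\label{rj}
r_V=-r_1\le\tfrac13L+C,\qquad e^{r_j}\le(Cj/V)^{1/3}\quad(j\le V/2).
\eeq
Let $\QQ$ be the law of independent signs $\varepsilon_{j,i}=\pm1$, where $1\le j\le V$ and $1\le i\le3$, with
\[
\QQ(\varepsilon_{j,i}=\pm1)=\frac{e^{\mp r_j/2}}{2\cosh(r_j/2)} .
\]
Under $\QQ$ define $b_j=\sum_{k\le j}\sum_i\varepsilon_{k,i}$.

\begin{prop}\label{prop1}
There is an absolute constant $C_0$ such that for every set $B$ of integer sequences,
\[
\PP\bigl((b_1,\dots,b_V)\in B\bigr)\le g^{C_0}\,\QQ\bigl((b_1,\dots,b_V)\in B\bigr).
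\]
\end{prop}

\begin{proof}
We first evaluate $W_g$. Formulas \eqref{tg} and \eqref{tW} give
\[
W_g=\frac{2^{8g-4}(6g-3)(5g-5)}{3^g}\,\frac{\langle\tau_2^{3g-3}\rangle_g}{(3g-3)!}.
\]
By Theorem A with $n=3g-3$ and Stirling's formula,
\[
\frac{\langle\tau_2^{3g-3}\rangle_g}{(3g-3)!}\sim\frac{3^{5g-5}\,(5g-6)!}{\pi\,4^g\,15^{3g-3}\,(3g-3)!}=g^{O(1)}\Bigl(\frac{25}{12}\Bigr)^g\Bigl(\frac ge\Bigr)^{2g}.
\]
Hence
\beq\label{Wg}
W_g=g^{O(1)}\Bigl(\frac{40g}{3e}\Bigr)^{2g}=g^{O(1)}\Bigl(\frac{10V}{3e}\Bigr)^{V/2}.
\eeq

Next we bound the weight of the ordered schemes with a given sequence $(b_j)$. Choose a first half-edge at each vertex, in one of $3^V$ ways. This numbers the half-edges by the pairs $(j,i)$. The ordered scheme and the choice are determined by the resulting matching of half-edges and by the root, for which there are $3V$ possibilities. Give a half-edge the sign $+1$ if it leads to a later vertex, and $-1$ otherwise. The partial sums of the signs are the numbers $b_j$.

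Fix the signs. Read them vertex by vertex, taking the negative signs first at each vertex. This gives a path from $0$ to $0$ with $3V$ steps $\pm1$. A step down from height $h$ can be matched with $h$ earlier half-edges. Each level is crossed equally often in the two directions. So the number of matchings is the product, over all steps, of the square root of the greater height of the step. For the three steps at vertex $j$ this height is at most $b_j+3$. Also $(b+3)^3/b^2\le b+63$ for $b\ge1$. Dropping the condition that there is one face, we obtain
\beq\label{count}
\PP\bigl((b_j)\bigr)\le\frac{CV}{3^VW_g}\sum_{\varepsilon}\prod_{j=1}^{V-1}(b_j+63)^{1/2},
\eeq
where the sum is over the signs with partial sums $(b_j)$.

Apply the inequality $z\le e^{z-1}$ to $z=(b_j+63)\Delta_j$. Summation by parts gives $\sum_jb_j\Delta_j=-\sum_{j,i}\varepsilon_{j,i}r_j$. Therefore
\[
\prod_{j=1}^{V-1}(b_j+63)^{1/2}\le e^{63r_V}\,\QQ(\varepsilon)\prod_{j=1}^{V-1}(e\Delta_j)^{-1/2}\prod_{j=1}^V\bigl(2\cosh(r_j/2)\bigr)^3 .
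\]
Since $|\rho'/\rho|\le3$, we have $1/V=\int_{r_j}^{r_{j+1}}\rho\le\Delta_j\,\rho(r_j)\,e^{3\Delta_j}$. Moreover $\rho(r)\cosh^6(r/2)=15/32$ for every $r$. Together with \eqref{rj}, this bounds the right-hand side by
\[
g^{C}\,8^V\Bigl(\frac{15V}{32e}\Bigr)^{V/2}\QQ(\varepsilon)=g^C\,3^V\Bigl(\frac{10V}{3e}\Bigr)^{V/2}\QQ(\varepsilon).
\]
Substituting this and \eqref{Wg} into \eqref{count} proves the proposition.
\end{proof}

\begin{lemma}\label{cuts}
There are absolute constants $J\ge2$ and $0<\delta<1/2$ such that the following event $\cE$ is very likely:
\[
|b_j-V\rho(r_j)|\le V^{2/3}\ \text{ for all }j,\qquad \min(b_j,b_{V-j})\ge2j\ \text{ for }J\le j\le\delta V.
\]
\end{lemma}

\begin{proof}
The mean of $b_j$ under $\QQ$ is $-3\sum_{k\le j}\tanh(r_k/2)$. The function $u\mapsto-3\tanh(F^{-1}(u)/2)$ is bounded and monotone, and its integral from $0$ to $u$ is $\rho(F^{-1}(u))$. So the mean is $V\rho(r_j)+O(1)$. By Hoeffding's inequality the first condition fails with $\QQ$-probability at most $2Ve^{-cV^{1/3}}$.

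If $b_j<2j$, then more than $j/2$ of the first $3j$ signs are negative. Each is negative with probability at most $e^{r_j}$. By \eqref{rj}, for $j\le V/2$,
\[
\QQ(b_j<2j)\le2^{3j}e^{jr_j/2}\le(C'j/V)^{j/6}
\]
with an absolute constant $C'\ge1$. This bound decreases in $j$ for $j\le\delta V$, where $\delta=1/(eC')$. Its sum over $J\le j\le\delta V$ is $O(g^{-C_0-2})$ if $J$ is a large enough integer. Now apply Proposition~\ref{prop1}. The bound on $b_{V-j}$ follows because (P1) is invariant under reversal of the order.
\end{proof}

\begin{lemma}\label{labels}
The vertex labels have the following properties.
\begin{enumerate}
\item[(a)] For each fixed $\eta>0$, it is very likely that $|y_j-r_j|\le\eta$ whenever $\eta V\le j\le(1-\eta)V$.
\item[(b)] For $0<\theta<1$ put $S_\pm=\sum_j\exp(\theta\max(\pm y_j,0))$. Then
\[
\EE[S_+S_-;\,\cE]\le C(1-\theta)^{-2J}g^2 .
\]
\item[(c)] $\sum_je^{3|y_j|/2}=O_P(g)$.
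\item[(d)] It is very likely that $\sigma_e\le L^3$ and $l_e^2/\sigma_e\le L^3$ for all edges $e$.
\end{enumerate}
\end{lemma}

\begin{proof}
Condition on an ordered scheme in $\cE$, and use (P2).

In the range of (a), the $j$th gap has mean $1/b_j=(1+o(1))\Delta_j=O(1/V)$. Since $r_{V/2}=O(1/V)$, part (a) follows from Bernstein's inequality for sums of independent exponential variables.

For $0<\theta\le3/2$ and $J\le j\le V/2$, the conditional mean of $e^{\theta|y_j|}$ is
\beq\label{product}
\prod_{i=j}^{V/2-1}\Bigl(1-\frac\theta{b_i}\Bigr)^{-1}\le C\Bigl(\frac Vj\Bigr)^{3/4}.
\eeq
Indeed $\theta/b_i\le3/(4i)$ for $i\le\delta V$, and $b_i\ge cV$ for the other indices. The same bound holds for $y_{V+1-j}$. The sum of these bounds over $j$ is $O(V)$.

The remaining $J-1$ gaps at each end have rates at least $1$. Their sum is tight, which gives (c). For $\theta<1$ they multiply \eqref{product} by at most $(1-\theta)^{-J}$. Since $S_+$ and $S_-$ depend on disjoint sets of gaps, this gives (b).

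By (b) with $\theta=1/2$, it is very likely that $y_V-y_1\le L^2$. Then (d) follows from \eqref{edge1} and Markov's inequality.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{s3}

Theorem B describes only the distances to the random point $x_*$. To reach all points we use the following lower bound on the area of balls, which is proved in Appendix~\ref{app}.

\begin{lemma}\label{balls}
It is likely that every closed ball of radius $1$ in $(S,D)$ has area at least $L^{-125}$.
\end{lemma}

Let $Z$ be a subset of $S$ defined in terms of the metric measure space. Its expected proportion of the area is $\PP(x_*\in Z)$. By Markov's inequality, Lemma~\ref{balls} and the bound $\cA\le81g$,
\beq\label{principle}
\PP(x_*\in Z)=O\bigl(g^{-1}L^{-126}\bigr)\quad\Longrightarrow\quad\text{it is likely that $Z$ contains no ball of radius $1$.}
\eeq

\begin{lemma}\label{tail}
There is an absolute constant $C_1$ such that
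\[
\PP\bigl(\ecc(x_*)>3L+C_1\log L\bigr)=O\bigl(g^{-1}L^{-126}\bigr).
\]
\end{lemma}

\begin{proof}
Let $H_e^+$ be the amount by which the labels of the trees grafted on $e$ exceed the greatest label on $e$. Define $H_e^-$ in the same way for the least label.

Condition on a skeleton in which all $\sigma_e\le L^3$. We claim that for all edges $e,f$ and all integers $h,h'\ge0$,
\beq\label{HH}
\PP\bigl(H_e^+\ge h,\ H_f^-\ge h'\mid\text{skeleton}\bigr)\le CL^6e^{-h-h'} .
\eeq
If $h=0$ or $h'=0$, this follows from \eqref{tree2}. Otherwise the event needs either two distinct trees, one for each inequality, or a single tree satisfying both. By (P4), the mean number of such pairs is at most $L^6v(h)v(h')$. By Lemma~\ref{both}, the mean number of such single trees is at most $512L^3e^{-h-h'}$. This proves \eqref{HH}.

Put $\theta=1-1/L$. By \eqref{D} we have $\ecc(x_*)=\max\Lambda-\min\Lambda$, so
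\[
e^{\theta\ecc(x_*)}\le\sum_{e,f}e^{\theta(y_e^+-y_f^-)}\,e^{\theta(O_e^++O_f^-)}\,e^{\theta(H_e^++H_f^-)} .
\]
We integrate the three factors from right to left. By \eqref{HH}, the last one contributes at most $CL^6(1-\theta)^{-2}$. By \eqref{edge2} and the Cauchy--Schwarz inequality, the middle one contributes at most $(1-\theta)^{-1}$. The sum of the first factors is at most $9S_+S_-$. Lemma~\ref{labels}(b) now gives
\[
\EE\Bigl[e^{\theta\ecc(x_*)};\ \cE,\ \max_e\sigma_e\le L^3\Bigr]\le CL^{2J+9}g^2 .
\]
The excluded event has probability $O(g^{-2})$. For $t\le4L$ we have $e^{-\theta t}\le e^{4-t}$. Markov's inequality proves the lemma with $C_1=2J+135$.
\end{proof}

For the lower bounds, call a point $x\in S$ {\it $A$-regular} if there is a number $m$ such that
\beq\label{regular}
\begin{gathered}
m\ge L-3\log L,\qquad \ecc(x)\ge m+L-3\log L-A,\\
\text{the set }\{z:|D(x,z)-m|\le A\}\text{ has area at least }44g .
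\end{gathered}
\eeq
A point within distance $1$ of an $A$-regular point is $(A+1)$-regular.

\begin{lemma}\label{reg}
There is an absolute constant $A$ such that, very likely, $\nu([-A,A])\ge g$ and $x_*$ is $A$-regular.
\end{lemma}

\begin{proof}
By Lemma~\ref{labels}(a), there is a constant $A_0$ such that, very likely, at least $5.7g$ edges have both end labels in $[-A_0,A_0]$. Condition on vertex labels with this property, and consider only these edges.

By \eqref{edge2} and \eqref{tree1}, each of them has mean length $1+l_e\ge1$, and the trees on it have mean total mass at least $8$. By the same formulas we can choose $A$ so large that, for each of them, the parts with labels in $[-A,A]$ have mean length at least $0.9$ and mean mass at least $7.9$. These lengths and masses have bounded second moments, and different edges are independent. For independent nonnegative variables one has
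\[
\PP\Bigl(\sum Y_i\le\sum\EE Y_i-t\Bigr)\le\exp\Bigl(-\frac{t^2}{2\sum\EE Y_i^2}\Bigr).
\]
Since $5.7\cdot7.9>45$, it is very likely that $\nu([-A,A])\ge g$ and that the set $\{|\Lambda|\le A\}$ has area at least $44g$.

Now condition on a skeleton with $\nu([-A,A])\ge g$. By \eqref{tree2}, the number of trees that reach a label below $-(L-3\log L)$ dominates a Poisson variable of mean $6e^{-A}L^3$. So it is very likely that $\min\Lambda\le-(L-3\log L)$. In the same way $\max\Lambda\ge L-3\log L$ is very likely. By \eqref{D}, the conditions \eqref{regular} then hold for $x_*$ with $m=-\min\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
The function $\ecc$ is $1$-Lipschitz. Hence Lemma~\ref{tail} and \eqref{principle} show that, likely,
\[
\diam S\le3L+C_1\log L+1 .
\]
This also justifies the reduction made after \eqref{rescale}.

Lemma~\ref{reg} and \eqref{principle} show that, likely, every point $x$ of $S$ is $(A+1)$-regular. Let $m_x$ be a corresponding value of $m$. In particular
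\[
\rad S\ge2L-6\log L-A-1 .
\]
Conversely $\rad S\le\ecc(x_*)$, and the moment bound in the proof of Lemma~\ref{tail} shows that $\ecc(x_*)\le2L+C\log L$ is likely.

It remains to bound the diameter from below. Put $h=L-\log L$. By \eqref{tree2} and Lemma~\ref{both},
\[
\nn(\max\tau\ge h,\ \min\tau>-5,\ |\tau|\le g)\ge(6-512e^{-5})e^{-h}-Ce^{-g/32}\ge e^{-h}=L/g .
\]
The skeleton very likely has length at least $g$, so it is likely that such a tree $\tau$ is present. Let $w\in S$ be the image of its root, and let $x\in S$ be the image of a point of $\tau$ with maximal label.

The two sets in \eqref{regular} attached to $w$ and to $x$ have area at least $44g$ each, while $\cA\le81g$. So they overlap in area at least $7g>|\tau|$. We may therefore choose a point $z$ in both sets which comes from a time outside the interval of $\tau$. Lemma~\ref{neck} gives
\[
m_x+A+1\ge D(x,z)\ge D(w,z)+h-10\ge m_w+h-A-11 .
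\]
Thus $m_x\ge2L-4\log L-C$. Using \eqref{regular} once more,
\[
\diam S\ge\ecc(x)\ge3L-7\log L-C .\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{s4}

We first determine the distribution of the labels along the skeleton.

\begin{lemma}\label{nu}
For every complex $\theta\ne0$ with $|\operatorname{Re}\theta|\le1$,
\[
\frac1g\int e^{\theta r}\,\nu(dr)\longrightarrow10\,\Gamma(2+\theta)\Gamma(2-\theta)\quad\text{in probability.}
\]
Moreover $\nu(\mathbb R)=O_P(g)$, and it is likely that $\nu$ is supported in $[-\frac34L,\frac34L]$.
\end{lemma}

\begin{proof}
Among the edges, exactly $(3j+b_j)/2$ have their lower end in the first $j$ vertices, and exactly $(3j-b_j)/2$ have their upper end there. By Lemmas \ref{cuts} and \ref{labels}(a), we have weak convergence in probability
\[
\frac1V\sum_e\delta_{y_e^\pm}\longrightarrow\frac{3\rho(r)\mp\rho'(r)}2\,dr=\frac{3\rho(r)}{1+e^{\mp r}}\,dr .
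\]
By Lemma~\ref{labels}(c), the integrals of $e^{\theta r}$ converge as well. The substitution $u=e^r/(1+e^r)$ turns $\rho(r)\,dr$ into $30u^2(1-u)^2du$. The Beta integral then gives
\beq\label{ends}
\frac1V\sum_ee^{\theta y_e^\pm}\longrightarrow\frac{3\pm\theta}8\,\Gamma(3+\theta)\Gamma(3-\theta).
\eeq

Put $Y_e=\int e^{\theta r}\nu_e(dr)$. By \eqref{edge2},
\[
\EE'Y_e=\frac2\theta\Bigl(\frac{e^{\theta y_e^+}}{2-\theta}-\frac{e^{\theta y_e^-}}{2+\theta}\Bigr).
\]
Since $\frac{3+\theta}{2-\theta}-\frac{3-\theta}{2+\theta}=\frac{10\theta}{4-\theta^2}$, formula \eqref{ends} yields
\[
\frac1V\sum_e\EE'Y_e\longrightarrow\frac52\,\Gamma(2+\theta)\Gamma(2-\theta).
\]

To control the fluctuations, put $M_e=\max|y_e^\pm|$ and $O_e=\max O_e^\pm$. Then $|Y_e|\le\sigma_e\,e^{M_e+O_e}$. By \eqref{edge2} we have $\EE'e^{3O_e/2}\le C$. By \eqref{edge1}, the $p$th conditional moment of $\sigma_e$ is $O((1+M_e)^p)$ for each fixed $p$. H\"older's inequality gives
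\[
\EE'|Y_e|^{5/4}\le Ce^{3M_e/2}.
\]
The sum of the right-hand sides is $O_P(g)$ by Lemma~\ref{labels}(c). The $Y_e$ are conditionally independent, so the inequality of von Bahr and Esseen \cite{vBE} gives
\[
\EE'\Bigl|\sum_e(Y_e-\EE'Y_e)\Bigr|^{5/4}\le C\sum_e\EE'|Y_e|^{5/4}=O_P(g).
\]
Thus the fluctuations are $o(g)$ in probability. As $V\sim4g$, the first assertion follows.

The same bounds give $\sum_e\sigma_e=O_P(g)$ and $\sum_ee^{3(M_e+O_e)/2}=O_P(g)$. These imply the last two assertions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Fix a real number $\xi\ne0$. Given the skeleton, $\int_0^{\cA}e^{i\xi\Lambda_s}ds$ is a sum over the Poisson process (P4). Its conditional variance is at most $\nu(\mathbb R)\,\nn(|\tau|^2)=O_P(g)$. By \eqref{tree1}, its conditional mean is
\[
\frac8{1+\xi^2}\int e^{i\xi r}\,\nu(dr).
\]
Lemma~\ref{nu} and the convergence $\cA/g\to80$ now give
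\[
\frac1\cA\int_0^{\cA}e^{i\xi\Lambda_s}\,ds\longrightarrow\Gamma(1+i\xi)\Gamma(1-i\xi)=\frac{\pi\xi}{\sinh\pi\xi}\quad\text{in probability.}
\]
This is the characteristic function of the logistic law. Hence the distribution of $\Lambda$ under the normalized area converges weakly in probability to that law. In particular its median tends to $0$. By \eqref{D},
\beq\label{median}
\med(x_*)+\min\Lambda\longrightarrow0\quad\text{in probability},
\eeq
and (i) follows.

For (ii), fix $s,s'\in\mathbb R$, and put $t=\log(120g)+s$ and $t'=\log(120g)+s'$. Condition on a skeleton with labels in $[-\frac34L,\frac34L]$. The number of trees that reach the label $-t$ is a Poisson variable. By \eqref{tree2}, its mean is
\[
\int v(t+r)\,\nu(dr)=(1+o(1))\,6e^{-t}\int e^{-r}\,\nu(dr).
\]
By Lemma~\ref{nu} the last integral is asymptotic to $20g$, so the mean tends to $e^{-s}$ in probability. In the same way the mean number of trees that reach $t'$ tends to $e^{-s'}$. By Lemma~\ref{both}, the mean number of trees that reach both is at most $512\,e^{-t-t'}\nu(\mathbb R)$, which tends to $0$. Therefore
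\[
\PP\bigl(-\min\Lambda<t,\ \max\Lambda<t'\bigr)\longrightarrow\exp\bigl(-e^{-s}-e^{-s'}\bigr).
\]
With \eqref{median} and $\ecc(x_*)=\max\Lambda-\min\Lambda$, this proves (ii).

Finally, (i) and (ii) show that $d_g(x,y)-\log(120g)$ converges in distribution to the sum of a logistic variable and an independent standard Gumbel variable. The first exceeds $r$ with probability $1/(1+e^r)$. The second is $-\log U$, where $U$ is exponential with rate~$1$. Integrating over $U$ gives \eqref{twopoint}.
\end{proof}

\appendix

\section{Proofs of Lemmas \ref{both}, \ref{neck} and \ref{balls}}\label{app}

\begin{proof}[Proof of Lemma \ref{both}]
Put $b=h+h'$. For $0<x<b$, let $w(x)$ be the $\nn$-measure of the trees which leave $(0,b)$ when their root has label $x$. In the equation $u''=4u^2-2\mu$ with $\mu=1/32$ we have $u=1/8+w/4$. Hence $w''=w+w^2$. The functions $v_0(x)=v(x)$ and $v_1(x)=v(b-x)$ satisfy the same equation.

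The measure of the trees that reach both $0$ and $b$ is $z=v_0+v_1-w$. Since $0\le w\le v_0+v_1$,
\[
z''=z+v_0^2+v_1^2-w^2\ge z-2v_0v_1 .
\]
Note that $v(x)\le16e^{-x}$ for $x\ge1$. If the maximum of $z$ on $[1,b-1]$ is attained in the interior, then $z''\le0$ there, and so $z\le2v_0v_1\le512e^{-b}$. At the two endpoints, $z\le v(b-1)\le512e^{-b}$. Now take $x=h'$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{neck}]
We prove the discrete inequality and pass to the limit. In the bijection of \cite{CMS}, the labels $\ell$ of consecutive corners of the one-face map differ by at most $1$. The edges of the quadrangulation join each corner to the next corner whose label is smaller by one, or to the distinguished vertex if there is no such corner. The labels are, up to a constant, the distances to the distinguished vertex.

Let $w$ be a vertex of a grafted tree, not on the skeleton, and let $U$ be the set of its strict descendants. The corners of $U\cup\{w\}$ form an interval $[i,j]$ whose two ends are corners of $w$. Suppose that an edge of the quadrangulation joins a vertex $u\in U$ to a vertex outside $U\cup\{w\}$. There are two cases.
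\begin{itemize}
\item The edge starts at a corner of $u$. Then the label $\ell(u)-1$ does not occur between that corner and $j$. Hence $\ell(u)\le\ell(w)$.
\item The edge ends at a corner of $u$. Then it passes over the corner $i$, and all the corners that it passes over have labels greater than $\ell(u)$. Hence $\ell(u)<\ell(w)$.
\end{itemize}
So every path from a vertex $x\in U$ to a vertex $z\notin U$ contains some $u\in U\cup\{w\}$ with $\ell(u)\le\ell(w)$. For this vertex,
\[
\dist(x,u)\ge\ell(x)-\ell(w),\qquad \dist(u,w)\le2\Bigl(\ell(w)-\min_{[i,j]}\ell\Bigr)+2 ,
\]
the second bound being the discrete form of \eqref{D}. Taking the path to be a geodesic, we get
\beq\label{discrete}
\dist(x,z)\ge\dist(w,z)+\ell(x)-\ell(w)-2\Bigl(\ell(w)-\min_{[i,j]}\ell\Bigr)-2 .
\eeq

By scaling and Skorokhod's representation, we may assume that $\cA=1$ and that the convergence in Theorem B is almost sure. The height function is positive on $(\alpha,\beta)$ and vanishes at $\alpha$ and $\beta$. Let $s\in(\alpha,\beta)$, and let $\eta>0$ be less than the height at $s$. Take $x$ and $z$ at corners approximating $s$ and $t$. Let $w$ be an ancestor of $x$ whose rescaled height tends to $\eta$.

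Every limit point of the rescaled interval $[i,j]$ is a subinterval of $(\alpha,\beta)$ that contains $s$ and has height $\eta$ at both ends. As $\eta\to0$, these ends tend to $\alpha$ and $\beta$. Passing to the limit in \eqref{discrete} proves the lemma for $s\in(\alpha,\beta)$. The cases $s=\alpha,\beta$ follow by continuity.
\end{proof}

\begin{proof}[Proof of Lemma \ref{balls}]
By It\^o's excursion theory, the trees under $\mathfrak M_g$ are coded by the excursions of a Brownian motion $X$ above its running minimum, until $X$ hits $-2\nu(\mathbb R)$. By Girsanov's formula, the factor $e^{-\cA/32}$ gives $X$ the drift $-1/4$. We extend $X$ to all times, independently of the skeleton. Put $I_s=-\min_{[0,s]}X$. Then
\[
\Lambda_s=\ell(I_s)+Z_s ,
\]
where $\ell$ lists the labels along the $12g-6$ sides of the edges, parametrized by length. Given $X$, the process $Z$ is centered Gaussian. The variance of $Z_s-Z_t$ is at most four times the oscillation of $X$ on $[s,t]$.

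For $|s-t|\le1$ and $\lambda\ge1$, this oscillation exceeds $\lambda|s-t|^{1/2}$ with probability at most $Ce^{-c\lambda^2}$. Consequently
\[
\PP\bigl(|I_s-I_t|+|Z_s-Z_t|>\lambda|s-t|^{1/4}\bigr)\le Ce^{-c\lambda}.
\]
Apply this with $\lambda=(k+1)L^2$ to all dyadic intervals of length $2^{-k}$ in $[0,81g]$, for all $k\ge0$. A union bound and chaining show that, likely,
\beq\label{holder}
|I_s-I_t|+|Z_s-Z_t|\le CL^2|s-t|^{1/5}\qquad(s,t\in[0,\cA],\ |s-t|\le1).
\eeq

Next condition on vertex labels and edge lengths as in Lemma~\ref{labels}(d). Along one edge, an increment of $\ell$ over a length $u$ is Gaussian. Its variance is at most $u$, and its mean is at most $l_eu/\sigma_e\le L^{3/2}u^{1/2}$ in absolute value. The same chaining argument shows that, likely, all these increments with $u\le1$ are at most $CL^2u^{1/5}$, on all edges at once.

Any $\lceil L^2\rceil$ consecutive sides belong to at least $L^2/2$ distinct edges. By \eqref{edge1}, their total length is at most $1$ with probability at most $e^{3/2}2^{-L^2/2}$. So it is likely that every interval of length $1$ meets at most $CL^2$ sides. It follows that
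\[
|\ell(a)-\ell(a')|\le CL^4|a-a'|^{1/5}\qquad(|a-a'|\le1).
\]

Combining this with \eqref{holder}, we find that $\Lambda$ oscillates by at most $CL^{-3/5}\le1/2$ on every time interval of length $L^{-125}$. By \eqref{D}, the image of such an interval in $S$ has diameter at most $1$. Every point of $S$ lies in one of these images, and the lemma follows.
\end{proof}

\end{document}
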